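\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Approximating Densest $k$-Subgraph \\ Beyond the Log-Density Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
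Since 2010, the best approximation known for Densest $k$-Subgraph with $k=n^\alpha$ has been essentially the log-density ratio $(n/k)^{\alpha}=n^{\alpha(1-\alpha)}$. The Sherali-Adams hierarchy has a matching integrality gap for every $\alpha$, and Sum-of-Squares has one for $\alpha\le 1/2$. Chlamt\'a\v{c} and Manurangsi asked whether this ratio is also the worst-case limit when $\alpha>1/2$.

We show that it is not, for any $\alpha\in(1/2,1)$. Our main result is a randomized polynomial time $O(n^\eps+(n/k)^{3/4})$-approximation on arbitrary graphs, for every constant $\eps>0$. A second algorithm beats the log-density ratio by a polynomial factor in the remaining range $1/2<\alpha\le 3/4$. Thus, under the Planted Dense Subgraph Conjecture, the log-density ratio is optimal exactly when $\alpha\le1/2$. We obtain corresponding improvements for Smallest $p$-Edge Subgraph.
\end{abstract}

\section{Introduction}

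The log-density framework of Bhaskara et al.~\cite{BCCFV10} designs approximation algorithms by first understanding random instances. One finds the point at which counting small witnesses stops detecting a planted solution, and then builds a worst-case algorithm that reaches the same point. The framework therefore yields both an algorithm and a prediction that the algorithm cannot be improved.

Its central example is Densest $k$-Subgraph (D$k$S), which asks for $k$ vertices of an $n$-vertex graph that induce as many edges as possible. When $k=n^\alpha$, the algorithm of~\cite{BCCFV10} has ratio $n^{\alpha(1-\alpha)+\eps}$ for any constant $\eps>0$. For $\alpha\le1/2$, the matching hardness follows from the case $\gamma=\alpha$ of the following conjecture (see~\cite{CDK12,CDM17,CM18}).

\begin{conjecture}[Planted Dense Subgraph Conjecture]\label{conj:pds}
Fix $0<\alpha\le 1/2$, $0<\gamma<1$ and a small $\eps>0$, and let $k=n^\alpha$. No polynomial time algorithm has constant advantage in distinguishing $\cG(n,n^{-\gamma})$ from the same graph with a copy of $\cG(k,k^{-\gamma-\eps})$ planted on $k$ random vertices.
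\end{conjecture}

The situation for $\alpha>1/2$ has been less clear. Chlamt\'a\v{c} and Manurangsi~\cite{CM18} proved that $\tilde\Omega(\log n)$ rounds of Sherali-Adams have integrality gap $n^{\alpha(1-\alpha)-o(1)}$ for every $\alpha$. Their instances are random graphs, and for $\alpha>1/2$ a spectral algorithm does better on them~\cite{BCCFV10}. However, that algorithm relies on all nontrivial eigenvalues being small, and a worst-case graph may have polynomially many large ones. This led to the following question.

\begin{question}[\cite{CM18}]\label{q:main}
For $\alpha>1/2$, can the log-density ratio be beaten on every graph? Or does some family of non-random instances make it optimal?
\end{question}

\subsection{Our Results}

We answer Question~\ref{q:main} for every $\alpha\in(1/2,1)$. Our main result replaces the exponent $\alpha$ in the ratio $(n/k)^\alpha$, which tends to $1$ as $k$ grows, by an absolute constant.

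\begin{theorem}\label{thm:large}
For every constant $\eps>0$, D$k$S has a randomized polynomial time approximation algorithm with ratio $O\big(n^\eps+(n/k)^{3/4}\big)$.
\end{theorem}

This improves on the log-density ratio whenever $\alpha>3/4$. A second algorithm covers the rest of the range.

\begin{theorem}\label{thm:small}
For every constant $\alpha\in(1/2,3/4]$, D$k$S with $k=n^\alpha$ has a randomized polynomial time approximation algorithm with ratio
\[O\big(n^{\alpha(1-\alpha)-(2\alpha-1)(1-\alpha)^2/16}\big).\]
\end{theorem}

Together they locate the exact point at which the prediction of the framework fails.

\begin{corollary}
For every constant $\alpha\in(1/2,1)$ there is a $\sigma>0$ such that D$k$S with $k=n^\alpha$ has a randomized polynomial time $O(n^{\alpha(1-\alpha)-\sigma})$-approximation. Hence, assuming Conjecture~\ref{conj:pds}, the exponent $\alpha(1-\alpha)$ is optimal if and only if $\alpha\le 1/2$.
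\end{corollary}

In particular, for every $\alpha>1/2$ our worst-case guarantee is polynomially smaller than the Sherali-Adams gap of~\cite{CM18}.

For comparison, Conjecture~\ref{conj:pds} rules out the ratio $(n/k)^{1/2-\eps}$ for every $\alpha\ge1/2$. To see this, take an instance with $k=\sqrt n$, replace each vertex by $t$ copies, and multiply $k$ by $t$. This preserves $n/k$ and scales the optimum by $\Theta(t^2)$. So, as $\alpha\to1$, Theorem~\ref{thm:large} closes half of the distance between the exponents of the known upper and lower bounds. Our results do not improve the ratio $n^{1/4+\eps}$ at $k=\sqrt n$.

In Smallest $p$-Edge Subgraph (S$p$ES), the goal is to find as few vertices as possible that induce at least $p$ edges. For solutions of size $n^\alpha$, the log-density ratio~\cite{CDK12} and the Sherali-Adams gap~\cite{CM18} both have exponent $\alpha(1-\alpha)/(1+\alpha)$. We beat this threshold as well.

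\begin{corollary}\label{cor:spes}
For every constant $\eps>0$, S$p$ES has a randomized polynomial time approximation algorithm with ratio $O\big(n^\eps+(n/\OPT)^{3/7}\log n\big)$. Moreover, for every constant $\alpha\in(1/2,1)$ there is a $\sigma>0$ such that instances with $\OPT=n^\alpha$ can be approximated within $O\big(n^{\alpha(1-\alpha)/(1+\alpha)-\sigma}\big)$.
\end{corollary}

\subsection{Related Work}

A greedy algorithm approximates D$k$S within $O(n/k)$~\cite{AITT00}, and Feige, Kortsarz and Peleg~\cite{FKP01} obtained a ratio slightly below $n^{1/3}$. Polynomial improvements over the log-density ratio in polynomial time were previously known only for restricted inputs, such as random and semi-random graphs~\cite{BCCFV10,KL20}.

On the negative side, the Sherali-Adams gap for $\alpha=1/2$ is due to Bhaskara et al.~\cite{BCVGZ12}. Jones, Potechin, Rajendran and Xu~\cite{JPRX23} proved matching Sum-of-Squares lower bounds for all $\alpha\le1/2$. When $n/k$ is a large constant, the Small Set Expansion Hypothesis implies hardness within a factor almost linear in $n/k$~\cite{GL22}. Under that hypothesis, the term $n^\eps$ in Theorem~\ref{thm:large} cannot be dropped.

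Our use of eigenspaces comes from work on Small Set Expansion. Arora, Barak and Steurer~\cite{ABS15} bound the number of large eigenvalues of a small-set expander by analyzing short walks. Barak et al.~\cite{BBH12} relate small-set expansion to the $2\to4$ norm of the projection onto the top eigenspace. The polynomial time algorithms of~\cite{BKS14,HT26} for this norm lose a fixed power of the dimension (the power $1/8$ in~\cite{HT26}). This is too much for our application, so we prove the bound that we need in Section~\ref{sec:sets}. Finally, the local test in Section~\ref{sec:test} and the steps in Section~\ref{sec:regimeB} are adapted from the caterpillar algorithm of~\cite{BCCFV10}.

\subsection{Our Technique}

Let $D=n/k$. After subsampling edges, we may assume that all degrees are roughly at most $D$ and that a hidden set $S$ of at most $k$ vertices has minimum degree roughly $d$. It suffices to find a small subgraph of logarithmic degree. Any set $Z$ that we can write down can be tested: either we find such a subgraph among the edges meeting $Z$, or $Z$ expands as it would in a random graph.

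The set $S$ has noticeable weight in the span of the eigenvectors with eigenvalue at least $\mu$, for some $\mu\gtrsim d$. Let $P$ be the projection onto this span. A vector in this span cannot concentrate on an expanding set, since each step of expansion reduces the weight it can have there by a factor $\mu^2/D$. When $d\ge D^{3/4}$, this shows that a unit vector in the span has squared norm at most about $(D/\mu)\sqrt{|Z|/n}$ on $Z$, provided that $Z$ and its iterated neighborhoods pass the test. The hidden set violates this bound by a factor $d/\sqrt D$.

The main technical step is to find \emph{some} violating set, losing only a factor $n^\delta$. We express the violation as a large value of a trilinear form, and search among restrictions of its tensor powers to subspaces. The analysis uses a spectral analogue of log-density: a vector is well spread if every listed subspace of dimension $R$ holds weight at most proportional to $R^\beta$. For $\beta=1/2$, singular value decompositions bound the value of the form on such vectors. We then lower $\beta$ to $0$ in small steps, at which point the condition holds for all vectors.

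For $d<D^{3/4}$ the above bound can fail on very small sets for harmless reasons. In that range we instead use $P$ to find a set $U$ whose intersection with $S$ is unusually large. Running caterpillar steps that keep returning to $U$ then gains a polynomial factor in every round, which cannot continue forever.

\subsection{Organization}

Section~\ref{sec:main} presents the algorithm and analyzes it, assuming one proposition about projections. That proposition is proved in Section~\ref{sec:sets}. Section~\ref{sec:approx} derives the approximation guarantees, and Section~\ref{sec:open} lists open questions.

\section{Our Algorithm and Its Properties}\label{sec:main}

All our results follow from the next theorem. For $r>2$ and $a\in[0,1]$, define
\begin{equation}\label{eq:phi}
\varphi_r(a)=\max\left\{(r-1+a)\cdot\frac{\min\{3a,\,1+a\}}{2},\ \ \min\left\{3a,\ \frac{5a+r-2}{2},\ \frac{3a+r-1}{2}\right\}\right\}.
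\end{equation}

\begin{theorem}\label{thm:main}
Let $1\le k\le K<n$. Write $D=n/K=n^{1/r}$ and $d=D^\theta$, and suppose that one of the following holds.
\begin{itemize}
\item[(A)] $\theta=3/4$, and $D\ge n^\eps$ for a constant $\eps>0$.
\item[(B)] $k=n^\alpha$, and $\alpha,r,\theta$ are constants with $1/2<\theta<\alpha<1$ and
\begin{equation}\label{eq:star}
\varphi_r(2\theta-1)>r(2\alpha-1)+\frac{2r(\alpha-\theta)}{\alpha(r-1)}.
\end{equation}
\end{itemize}
Then there is a randomized polynomial time algorithm with the following guarantee. Given $\rho\ge1$ and an $n$-vertex graph $G$ that has a subgraph with at most $k$ vertices and average degree at least $\rho d$, it outputs, with probability $1-O(n^{-2})$, a subgraph with at most $4K$ vertices and average degree at least $\rho$.
\end{theorem}

Note that $r=O(1)$ in both regimes, and that $k\le K$ forces $r\ge1/(1-\alpha)>2$ in regime (B).

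\paragraph{Notation.}
We assume that $n$ is large, and logarithms are base $2$. The symbols $\lesssim$ and $\gtrsim$ hide factors $(\log n)^{O(1)}$. Let $V$ be the vertex set. We write $N(Z)$ for the set of vertices with a neighbor in $Z$, and $e(X,Y)$ for the number of adjacent ordered pairs in $X\times Y$. The projection onto a set of coordinates, or onto a subspace, $Z$ is denoted $\Pi_Z$. Unmarked norms are Euclidean or operator norms.\footnote{We describe all linear algebra in exact arithmetic. The estimates are insensitive to constant factors, so it is enough to compute eigenvectors and singular vectors to polynomially many bits, after moving each threshold $\mu$ slightly away from the spectrum.}

For an orthogonal projection $P$ on $\R^V$ and a family $\cZ$ of nonempty subsets of $V$, let
\[
w(P,\cZ)=\max_{Z\in\cZ}\frac{\|P\Pi_Z\|^2}{\sqrt{|Z|}},\qquad w_\infty(P)=\max_{u\in V}\|Pe_u\|.
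\]
The following proposition is proved in Section~\ref{sec:sets}.

\begin{proposition}\label{prop:sets}
For every constant $\delta>0$ there is a polynomial time algorithm that, given a nonzero orthogonal projection $P$ on $\R^V$, outputs a family $\cZ$ with the following properties. For every nonempty $S\subseteq V$, writing $\eta=\|P\one_S\|^2/|S|$,
\begin{itemize}
\item[(i)] $w(P,\cZ)\ge\Omega(n^{-\delta})\cdot\eta/\sqrt{|S|}$, and
\item[(ii)] some $U\in\cZ$ satisfies $\displaystyle\frac{|U\cap S|^2}{|U|}\ge\Omega(n^{-\delta})\cdot\frac{\eta^3}{w(P,\cZ)\,w_\infty(P)}$.
\end{itemize}
\end{proposition}

\subsection{Testing a Set}\label{sec:test}

Let $L=\lceil12\log n\rceil$. For $Z\subseteq V$ put $c(Z)=\max\{1,\lceil|Z|/K\rceil\}$, and let $T(Z)$ be the set of vertices with more than $2Lc(Z)$ neighbors in $Z$.

\begin{lemma}\label{lem:test}
There is a polynomial time test that, given a graph $H$ with adjacency matrix $A$ and a set $Z$, either finds a nonempty set $X$ with $|X|\le4K$ that induces at least $3|X|\log n$ edges, or declares that $Z$ \emph{passes}. If $Z$ passes, then:
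\begin{itemize}
\item[(a)] $e(X,Y)\le L|X|+Lc(Z)|Y|$ for all $X\subseteq Z$ and $Y\subseteq V$;
\item[(b)] $|T(Z)|\le K$;
\item[(c)] $\|A\Pi_Z\|^2\le4L\Delta c(Z)$ whenever $H$ has maximum degree at most $\Delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Split $Z$ into $c(Z)$ parts of size at most $2K$. For each part, form the bipartite graph of adjacent pairs between that part and a copy of $V$, and repeatedly delete vertices of degree less than $L$.

Suppose that something survives, with sides $Z'\subseteq Z$ and $Y$. Let $Y'$ consist of $\min\{|Y|,|Z'|\}$ vertices of $Y$. Then $e(Z',Y')\ge L|Z'|$. So $X=Z'\cup Y'$ has at most $2|Z'|\le 4K$ vertices and induces at least $L|Z'|/2\ge 3|X|\log n$ edges.

If nothing survives for any part, then $Z$ passes. Color an adjacent pair $(u,v)\in Z\times V$ red if $u$ was deleted before $v$, and blue otherwise. Each $u\in Z$ is the first vertex of at most $L$ red pairs, and each $v\in V$ is the second vertex of at most $Lc(Z)$ blue pairs. This gives (a). Applying (a) to $Z$ and $T=T(Z)$ gives $2Lc(Z)|T|\le L|Z|+Lc(Z)|T|$, so $|T|\le|Z|/c(Z)\le K$. Finally, the squared norm of a $0/1$ matrix is at most its largest row sum times its largest column sum. The red and blue parts of $A\Pi_Z$ therefore both have squared norm at most $L\Delta c(Z)$, which gives (c).
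\end{proof}

\subsection{The Algorithm}\label{sec:alg}

The algorithm depends on two constants: a small $\delta>0$ and a large number of rounds. It stops and outputs $G[X]$ as soon as a test finds a set $X$.

\begin{enumerate}
\item Form $H$ by keeping each edge of $G$ independently with probability $1/\rho$.
\item Test $V$ and $T(V)$, and then delete from $H$ all edges that meet $T(V)$. From now on $H$ has maximum degree at most $\Delta=2L\lceil D\rceil\lesssim D$. Let $A$ be its adjacency matrix.
\item For every $\mu\le\Delta$ of the form $2^id/16$ with $i\ge0$, let $P_\mu$ be the projection onto the eigenvectors of $A$ with eigenvalue at least $\mu$. If $P_\mu\neq0$, compute the family $\cZ_\mu$ of Proposition~\ref{prop:sets}.
\item List all singletons and all members of the families $\cZ_\mu$. In each round, add to the list the sets $N(Z)$, $T(Z)$, $V\setminus Z$ and $Z\cap Z'$, for all listed $Z,Z'$.
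\item Test every listed set.
\end{enumerate}

The list has polynomial size, so the algorithm runs in polynomial time. The analysis applies the operations of Step 4 only a constant number of times, and we take the number of rounds to be that constant.

We first check that any output is correct. Write $e_G(X)$ and $e_H(X)$ for the numbers of induced edges. A sum of independent indicators is at least $t$ with probability at most $2^{-t}$ whenever $t$ is at least six times its mean. By a union bound, with probability $1-O(n^{-2})$ every nonempty $X$ satisfies
\[e_H(X)<\max\{6e_G(X)/\rho,\ 3|X|\log n\}.\]
In that case, any set $X$ found by a test has $e_G(X)\ge\rho|X|/2$, as required.

Next, let $S_0$ be the vertex set of the promised subgraph. Since $d\ge n^{\Omega(1)}$, the Chernoff bound shows that $S_0$ induces at least $d|S_0|/4$ edges after Step 1, except with probability $\exp(-n^{\Omega(1)})$. We condition on both events. It remains to show that some test finds a set, so \emph{we assume from now on that every tested set passes}, and derive a contradiction.

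\begin{lemma}\label{lem:hidden}
There is a nonempty set $S$ with $|S|\le k$ such that $H[S]$ has minimum degree at least $d/8$. Moreover, for some $\mu$ in Step 3, we have $\eta:=\|P_\mu\one_S\|^2/|S|\gtrsim d/\mu$.
\end{lemma}

\begin{proof}
We have $|T(V)|\le K$, and $T(V)$ passes. By Lemma~\ref{lem:test}(a), Step 2 deletes at most $2L|S_0|$ edges inside $S_0$. At least $d|S_0|/8$ edges remain, so some subset $S$ has minimum degree at least $d/8$. Grouping the eigenvalues dyadically gives
\[\frac d8|S|\le\one_S^\top A\one_S\le\frac d{16}|S|+\sum_\mu2\mu\|P_\mu\one_S\|^2,\]
and the sum has $O(\log n)$ terms.
\end{proof}

Fix these $S$ and $\mu$, and write $P=P_\mu$, $w=w(P,\cZ_\mu)$ and $w_\infty=w_\infty(P)$. Let $a=2\theta-1$, so that $d^2=D^{1+a}$. Since $d\lesssim\mu\lesssim D$, there is an $a'\in[a,1]$ such that
\begin{equation}\label{eq:aprime}
D^{1+a'}\lesssim\mu^2\lesssim D^{1+a'},\qquad\text{and hence}\qquad\eta\gtrsim D^{-(a'-a)/2}.
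\end{equation}

\subsection{Eigenvectors Avoid Sets That Pass}

\begin{lemma}\label{lem:mass}
Let $Z$ be a singleton or a member of $\cZ_\mu$. Write $|Z|=nD^{-y}$ with $y\in[0,r]$, and let $J=\lfloor y\rfloor$. Then
\begin{align}
\|P\Pi_Z\|^2&\lesssim D^{-a'i}\qquad\text{for every integer }0\le i\le J,\label{eq:mass1}\\
\|P\Pi_Z\|^2&\lesssim D^{-a'(J+1)+(J+1-y)}.\label{eq:mass2}
\end{align}
\end{lemma}

\begin{proof}
Let $Z_0=Z$ and $Z_{l+1}=N(Z_l)$. The sets $Z_0,\dots,Z_J$ are listed, and $|Z_l|\le\Delta^l|Z|$. Thus $c(Z_l)\lesssim\max\{1,D^{l+1-y}\}$. By Lemma~\ref{lem:test}(c),
\[\|A\Pi_{Z_l}\|^2\lesssim D\quad\text{for }l<J,\qquad\|A\Pi_{Z_J}\|^2\lesssim D\cdot D^{J+1-y}.\]
All eigenvalues of $A$ on the range of $P$ are at least $\mu$, so
\[\|P\Pi_Z\|\le\mu^{-i}\|A^i\Pi_Z\|\le\mu^{-i}\prod_{l<i}\|A\Pi_{Z_l}\|.\]
Both bounds now follow from~\eqref{eq:aprime}.
\end{proof}

\begin{lemma}\label{lem:w}
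We have $w\lesssim D^{-(r-1+a')\min\{a',1/2\}}$. If $r>2$, then also $w\,w_\infty\lesssim D^{-\varphi_r(a')}$.
\end{lemma}

\begin{proof}
Take the geometric mean of~\eqref{eq:mass1} with $i=J$ and~\eqref{eq:mass2}, with weights $1-a'$ and $a'$. This gives $\|P\Pi_Z\|^2\lesssim D^{-a'(y-1+a')}$. Also $\|P\Pi_Z\|\le1$ and $\sqrt{|Z|}=D^{(r-y)/2}$. Hence $\|P\Pi_Z\|^2/\sqrt{|Z|}\lesssim D^{-E(y)}$, where
\[E(y)=\max\{0,\ a'(y-1+a')\}+(r-y)/2.\]
The function $E$ decreases up to $y=1-a'$ and is linear after that. Its minimum on $[0,r]$ is therefore at $y=1-a'$ or at $y=r$, and equals $(r-1+a')\min\{a',1/2\}$. This is the first claim. Singletons have $y=r$, so $w_\infty^2\lesssim D^{-a'(r-1+a')}$. Multiplying gives the first expression in~\eqref{eq:phi}.

For the second expression, let $r>2$. If $J\ge2$, then~\eqref{eq:mass1} gives $\|P\Pi_Z\|^2\lesssim D^{-2a'}$. In particular $w_\infty\lesssim D^{-a'}$. If $J\in\{0,1\}$, the unweighted geometric mean of~\eqref{eq:mass1} with $i=J$ and~\eqref{eq:mass2} gives
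\[\|P\Pi_Z\|^2/\sqrt{|Z|}\lesssim D^{-a'(J+1/2)-(r-J-1)/2}.\]
So $w\lesssim D^{-\min\{2a',\,(3a'+r-2)/2,\,(a'+r-1)/2\}}$, and we multiply by $w_\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} in Regime (A)}

Here $a'\ge a=1/2$, and $|S|\le K=D^{r-1}$. Combining Proposition~\ref{prop:sets}(i), \eqref{eq:aprime} and Lemma~\ref{lem:w},
\[n^{-\delta}D^{-(a'-a)/2}D^{-(r-1)/2}\lesssim w\lesssim D^{-(r-1+a')/2}.\]
This says that $D^{1/4}\lesssim n^\delta$. Since $D\ge n^\eps$, the choice $\delta=\eps/8$ gives a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:main} in Regime (B)}\label{sec:regimeB}

By~\eqref{eq:star}, we can fix a constant $g$ with
\begin{equation}\label{eq:g}
\frac{2r(\alpha-\theta)}{\alpha(r-1)}<g<\varphi_r(a)-r(2\alpha-1).
\end{equation}

\subsubsection{A Set with Large Overlap}

The whole vertex set has $|V\cap S|^2/|V|\le k^2/n$. We first find a set that does polynomially better.

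\begin{lemma}\label{lem:seed}
If $\delta$ is small enough, some listed set $U$ has $|U|>K$ and $|U\cap S|^2/|U|\ge D^gk^2/n$.
\end{lemma}

\begin{proof}
Both expressions in~\eqref{eq:phi} are continuous in $a$, with slope at least $3/2$ on every piece. For the first one the slopes are $\frac32(r-1+2a)$ when $a<1/2$ and $\frac12(r+2a)$ when $a>1/2$. Hence $\varphi_r(a')-\frac32(a'-a)\ge\varphi_r(a)$. By Proposition~\ref{prop:sets}(ii), \eqref{eq:aprime} and Lemma~\ref{lem:w}, some $U\in\cZ_\mu$ has
\[|U\cap S|^2/|U|\gtrsim n^{-\delta}D^{\varphi_r(a)}.\]
Since $k^2/n=D^{r(2\alpha-1)}$, the required inequality follows from~\eqref{eq:g} for small $\delta$.

While $|U|\le K$, replace $U$ by $N(U)$. By Lemma~\ref{lem:test}(a),
\[\tfrac d8|U\cap S|\le e(U\cap S,\,N(U)\cap S)\le L|U\cap S|+L|N(U)\cap S|.\]
So a replacement multiplies $|U\cap S|$ by at least $d/(16L)$, and $|U|$ by at most $\Delta$. As $d^2/D=D^a$ is polynomially large, $|U\cap S|^2/|U|$ does not decrease. As $|U\cap S|$ grows polynomially, there are only $O(1)$ replacements.
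\end{proof}

Let $s=|U|$ and $\kappa=|U\cap S|$. Then $\kappa^2\ge Kk^2/n=k^2/D$, so $d\kappa/k\ge D^{a/2}$ is polynomially large.

Put $U_1=U$ and $U_2=V\setminus T(U)$. Every vertex of $U_1$ has at most $\Delta_1=\Delta\lesssim D$ neighbors in $U_2$. Every vertex of $U_2$ has at most $\Delta_2=2Lc(U)\lesssim s/K$ neighbors in $U_1$.

We have $e(U\cap S,S)\ge d\kappa/8$. The set $T(U)$ has size at most $K$ and passes, so $e(U\cap S,\,T(U)\cap S)\le2Lk=o(d\kappa)$. Therefore the bipartite graph of adjacent pairs between $U_1\cap S$ and $U_2\cap S$ has at least $d\kappa/16$ edges. Repeatedly delete vertices of degree less than $d_1=d/64$ on the first side, and less than $d_2=d\kappa/(64k)$ on the second. This removes at most $d\kappa/32$ edges. We are left with nonempty sets $S_1\subseteq U_1$ and $S_2\subseteq U_2$ such that, for $\{i,j\}=\{1,2\}$,
\begin{equation}\label{eq:degs}
\text{each vertex of $S_i$ has at least $d_i$ neighbors in $S_j$,}\qquad\frac{d_i}{|S_j|}\ge\frac d{64k},\qquad d_i\ge4L.
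\end{equation}

\subsubsection{Caterpillar Steps}

Define $\beta$ by $K^\beta=k/d$. Explicitly, $\beta=(\alpha r-\theta)/(r-1)$, so
\begin{equation}\label{eq:beta}
\alpha<\beta<1,\qquad\beta-\theta=\frac{r(\alpha-\theta)}{r-1}.
\end{equation}
For nonempty $Z\subseteq U_i$, define the potential $\psi_i(Z)=|Z\cap S_i|/|Z|^\beta$.

\begin{lemma}\label{lem:step}
Let $\{i,j\}=\{1,2\}$, and let $Z\subseteq U_i$ be a listed set that meets $S_i$. Within $O(1)$ further rounds, the list contains a set $Z'\subseteq U_j$ with $\psi_j(Z')\gtrsim\psi_i(Z)\cdot d_i/\Delta_i^\beta$.
\end{lemma}

\begin{proof}
Let $X=Z\cap S_i$, so that $e(X,S_j)\ge d_i|X|$.

\emph{Case 1: $|Z|\le K$.} Take $Z'=N(Z)\cap U_j$, which has at most $\Delta_i|Z|$ vertices. By Lemma~\ref{lem:test}(a), $d_i|X|\le L|X|+L|Z'\cap S_j|$. Thus $|Z'\cap S_j|\ge d_i|X|/(2L)$.

\emph{Case 2: $|Z|>K$ and $e(X,\,S_j\cap T(Z))\ge d_i|X|/2$.} Take $Z'=T(Z)\cap U_j$, which has at most $K<|Z|$ vertices. Lemma~\ref{lem:test}(a), applied to $T(Z)$, gives $d_i|X|/2\le L|X|+L|Z'\cap S_j|$. Thus $|Z'\cap S_j|\ge d_i|X|/(4L)$.

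\emph{Case 3: neither of the above.} By~\eqref{eq:degs}, some $v\in S_j\setminus T(Z)$ has at least $d_i|X|/(2|S_j|)\gtrsim(d/k)|X|$ neighbors in $X$. Let $Z''=Z\cap N(\{v\})$. Since $v\notin T(Z)$, we have $|Z''|\le4L|Z|/K$. Hence
\[\psi_i(Z'')\gtrsim(d/k)K^\beta\,\psi_i(Z)=\psi_i(Z).\]
Moreover $|Z''|\le4LD\le K$, because $K=D^{r-1}$ and $r>2$. Now apply Case 1 to $Z''$.
\end{proof}

\subsubsection{Putting Things Together}

Applying Lemma~\ref{lem:step} twice brings us back to a subset of $U_1$. Up to polylogarithmic factors, the potential is multiplied by at least
\[\Gamma=\frac{d^2\kappa}{k}\left(\frac K{Ds}\right)^\beta=\frac d{D^\beta}\cdot\frac\kappa{s^\beta}.\]
Lemma~\ref{lem:seed} gives $s\le\kappa^2n/(D^gk^2)$. Using $\kappa\le k$ and $\beta>1/2$, and then $k=dK^\beta$ and $n=KD$,
\[\frac\kappa{s^\beta}\ge\left(\frac{D^gk^2}n\right)^\beta k^{1-2\beta}=D^{g\beta}\cdot\frac k{n^\beta}=D^{g\beta}\cdot\frac d{D^\beta}.\]
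Thus $\Gamma\ge D^{g\beta-2(\beta-\theta)}$, and the exponent is a positive constant by~\eqref{eq:g} and~\eqref{eq:beta}. We start from $\psi_1(U_1)\ge1/n$. After a constant number of applications of Lemma~\ref{lem:step} the potential exceeds $n$, which is impossible.\qed

\section{Finding Sets from a Projection}\label{sec:sets}

We now prove Proposition~\ref{prop:sets}. Enlarging $\cZ$ preserves both of its properties, so we construct one family for each part and output their union.

The \emph{level sets} of $f\in\R^V$ are the sets $Z_1\subset\dots\subset Z_n$, where $Z_i$ consists of the $i$ coordinates of largest absolute value. We write $f_{(i)}$ for the $i$th largest absolute value. If $f=Pf$ and $\cZ$ contains the level sets of $f$, then $if_{(i)}^2\le\|\Pi_{Z_i}Pf\|^2\le\|P\Pi_{Z_i}\|^2\|f\|^2$. Therefore
\begin{equation}\label{eq:decay}
f_{(i)}^2\le w(P,\cZ)\,\|f\|^2/\sqrt i.
\end{equation}

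\subsection{A Bound for Trilinear Forms}

Let $M$ be a trilinear form on real inner product spaces $H_1,H_2,H_3$ of dimensions $R_1,R_2,R_3$. Let $\|M\|$ be its maximum over unit vectors, and let $\|M\|_F$ be the Euclidean norm of its coefficients. A \emph{restriction of order $j$} is the form $M'$ obtained by restricting $M^{\otimes j}$ to nonzero subspaces $Y_i\subseteq H_i^{\otimes j}$. Its \emph{score} is
\[\left(\frac{\|M'\|_F}{(\dim Y_1\cdot\dim Y_2\cdot\dim Y_3)^{1/4}}\right)^{1/j}.\]

\begin{lemma}\label{lem:tensor}
For every constant $\delta>0$ there is a polynomial time algorithm that, given $M$, outputs a restriction of order $O(1)$ and score $\Omega\big((R_1R_2R_3)^{-\delta}\big)\cdot\|M\|$.
\end{lemma}

\subsubsection{Setting up the Argument}

A \emph{procedure} is a polynomial time algorithm that, given $M$, outputs four nonempty lists. One is a list of restrictions. The others are, for each $i\in\{1,2,3\}$, a list $\mathcal L_i$ of nonzero subspaces $Y\subseteq H_i^{\otimes j}$, where $j=j(Y)$ is called the order of $Y$. All orders must be bounded by a constant. Let $Q$ be the largest score in the first list, and for $z\in H_i$ define
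\[N_i^\gamma(z)=\max_{Y\in\mathcal L_i}\left(\frac{\|\Pi_Yz^{\otimes j(Y)}\|}{(\dim Y)^{\gamma/2}}\right)^{1/j(Y)}.\]
Exponents $\beta\in[0,1/2]$ and $\gamma_i,c_i\ge0$ are \emph{achievable} if there are a procedure and a constant $C\ge1$ such that, for all $M$ and all $z_1,z_2,z_3$,
\begin{equation}\label{eq:ach}
|M(z_1,z_2,z_3)|\le C\,Q^{1-2\beta}\,\|M\|_F^{2\beta}\,\prod_{i=1}^3R_i^{c_i}N_i^{\gamma_i}(z_i).
\end{equation}
The lists depend on $M$ but not on the vectors $z_i$. Adding items to the lists, or increasing some $c_i$, preserves~\eqref{eq:ach}.

Given a positive semidefinite matrix $\Sigma$, sort its eigenvectors by nonincreasing eigenvalue. Its \emph{blocks} are the spans of the eigenvectors with index in $[2^s,2^{s+1})$, for $s=0,1,\dots$. There are logarithmically many blocks, and on a block $X$ all eigenvalues are at most $\tr\Sigma/\dim X$. In the same way, the singular value decomposition of a bilinear form $F$ gives pairs of blocks $(X,X')$ of equal dimension, on which the singular values are at most $\|F\|_F/\sqrt{\dim X}$. Hence
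\begin{equation}\label{eq:svd}
|F(x,x')|\le\|F\|_F\sum_{(X,X')}\frac{\|\Pi_Xx\|}{(\dim X)^{1/4}}\cdot\frac{\|\Pi_{X'}x'\|}{(\dim X')^{1/4}}.
\end{equation}

\begin{claim}\label{cl:base}
For every $c>0$, the exponents $\beta=\gamma_i=1/2$ and $c_i=c$ are achievable.
\end{claim}

\begin{proof}
View $M$ as a bilinear form on $H_1\times(H_2\otimes H_3)$. For each of its pairs of blocks $(X,W)$, put $X$ in $\mathcal L_1$. Next write
\[\|\Pi_W(z_2\otimes z_3)\|^2=F_W(z_2^{\otimes2},z_3^{\otimes2}),\]
where the bilinear form $F_W$ is obtained by rearranging the entries of $\Pi_W$. Then $\|F_W\|_F=\sqrt{\dim W}$. Put the blocks of $F_W$ in $\mathcal L_2$ and $\mathcal L_3$. By~\eqref{eq:svd} for $F_W$,
\[\|\Pi_W(z_2\otimes z_3)\|^2\le(1+2\log R_2)\sqrt{\dim W}\;N_2^{1/2}(z_2)^2\,N_3^{1/2}(z_3)^2.\]
Substituting this into~\eqref{eq:svd} for $M$ gives
\[|M(z_1,z_2,z_3)|\le(1+\log R_1)\sqrt{1+2\log R_2}\;\|M\|_F\prod_iN_i^{1/2}(z_i).\]
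The logarithms are $O(R_1^cR_2^c)$. The list of restrictions may consist of $M$ alone.
\end{proof}

\subsubsection{Lowering One Exponent}

The next claim is the heart of the argument. It lowers one exponent $\gamma_i$, and at the same time recovers almost all of a factor $R_i^{h/2}$.

\begin{claim}\label{cl:leg}
Let $h>0$ and $c\ge h/2$. Suppose that an achievable choice of exponents has $(\gamma_1,c_1)=(\beta+h,\ c+h/2)$. Then for every $\xi>0$ it remains achievable when $(\gamma_1,c_1)$ is replaced by $(\beta,\ c+\xi)$. The same holds for the indices $2$ and $3$.
\end{claim}

\begin{proof}
Assume $M\neq0$. View $M$ as a matrix with rows indexed by $H_1$, and let $\Sigma=MM^\top$, so that $\tr\Sigma=\|M\|_F^2$.

\emph{The new procedure.} For each block $X$ of $\Sigma$, we build a tree of subspaces with root $X$ and constant depth $t$. At a node $Y\subseteq X^{\otimes j}$ of depth less than $t$, run the old procedure on the restriction $M_Y$ of $M^{\otimes j}$ to $(Y,H_2^{\otimes j},H_3^{\otimes j})$. The children of $Y$ are the members $Y'\subseteq Y^{\otimes j'}\subseteq X^{\otimes jj'}$ of the list $\mathcal L_1$ of this run.

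The new list $\mathcal L_1$ consists of the blocks $X$. Each of the other three new lists is the union of the corresponding lists over all runs. Here an item of order $j'$ for $M_Y$ is regarded as an item of order $jj'$ for $M$.

\emph{Analysis.} Fix $z_2,z_3$, and define $v\in H_1$ by $\langle v,z\rangle=M(z,z_2,z_3)$. With $C$ the old constant, and $Q,N_2,N_3$ taken from the new lists, put
\[B=C\,Q^{1-2\beta}\,R_2^{c_2}R_3^{c_3}\,N_2^{\gamma_2}(z_2)\,N_3^{\gamma_3}(z_3).\]
In the run on $M_Y$, with vectors $z_2^{\otimes j}$ and $z_3^{\otimes j}$, the corresponding product is at most $B^j$.

Fix a block $X$, and let $\lambda=\|M\|_F^2/\dim X$. For a node $Y$ of order $j$ in its tree, define
\[R_Y=(\dim Y)^{1/j},\qquad f(Y)=\frac{\|\Pi_Yv^{\otimes j}\|^{1/j}}{\lambda^\beta R_Y^{\beta/2+c}}.\]
Since $\Sigma\preceq\lambda I$ on $X$, we have $\|M_Y\|_F^2=\tr(\Pi_Y\Sigma^{\otimes j})\le(\lambda R_Y)^j$.

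Let $Y$ have depth less than $t$, and let $u=\Pi_Yv^{\otimes j}$. Then $M_Y(u,z_2^{\otimes j},z_3^{\otimes j})=\|u\|^2$. Also $\Pi_{Y'}u^{\otimes j'}=\Pi_{Y'}v^{\otimes jj'}$ for every child $Y'$. Apply~\eqref{eq:ach} to $M_Y$ and these three vectors, and take $j$th roots. For the child $Y'$ that attains the maximum in $N_1^{\beta+h}(u)$, we get
\[f(Y)^2\lambda^{2\beta}R_Y^{\beta+2c}\ \le\ B\cdot(\lambda R_Y)^\beta\cdot R_Y^{c+h/2}\cdot\frac{f(Y')\,\lambda^\beta R_{Y'}^{\beta/2+c}}{R_{Y'}^{(\beta+h)/2}}.\]
Since $R_{Y'}\le R_Y$ and $c\ge h/2$, this simplifies to
\[f(Y)^2\le B\,f(Y')\,(R_{Y'}/R_Y)^{c-h/2}\le B\,f(Y').\]
Following such children from the root, we reach a node $Y_t$ of depth $t$ with $f(X)^{2^t}\le B^{2^t-1}f(Y_t)$. On the other hand $Y_t$ lies in a tensor power of $X$, so
\[f(Y_t)\le\|\Pi_Xv\|/\lambda^\beta\le f(X)\,R_1^{1/4+c}.\]
Choosing $t$ with $(1/4+c)/(2^t-1)\le\xi/2$, we conclude that $f(X)\le BR_1^{\xi/2}$.

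Finally, for any $z_1$,
\begin{align*}
|M(z_1,z_2,z_3)|&\le\sum_X\|\Pi_Xz_1\|\,\|\Pi_Xv\|\\
&\le\sum_XN_1^\beta(z_1)(\dim X)^{\beta/2}\cdot BR_1^{\xi/2}\left(\frac{\|M\|_F^2}{\dim X}\right)^\beta(\dim X)^{\beta/2+c}\\
&\le(1+\log R_1)\,R_1^{c+\xi/2}\,B\,\|M\|_F^{2\beta}\,N_1^\beta(z_1).
\end{align*}
The logarithm is $O(R_1^{\xi/2})$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tensor}]
Let $h=1/(2m)\le\delta$ for an integer $m$. We show by induction on $l=0,\dots,m$ that the exponents
\[\beta=\gamma_i=1/2-lh,\qquad c_i=h/2+lh^2\]
are achievable. The case $l=0$ is Claim~\ref{cl:base}.

For the inductive step, add $M$ itself to the list of restrictions, so that $\|M\|_F\le Q\prod_iR_i^{1/4}$. Applying this to a factor $\|M\|_F^{2h}$ in~\eqref{eq:ach} lowers $\beta$ by $h$ and raises each $c_i$ by $h/2$. Now apply Claim~\ref{cl:leg} with $\xi=h^2$ to each of the three indices in turn.

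At $l=m$ we have $\beta=\gamma_i=0$ and $c_i=h$. Since $N_i^0(z)\le\|z\|$, inequality~\eqref{eq:ach} becomes $\|M\|\le CQ(R_1R_2R_3)^h$. We output a listed restriction of score $Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sets}(i)}

Consider the trilinear form on three copies of $\R^V$ given by
\[M(z_1,z_2,z_3)=\sum_{u\in V}z_1(u)\,(Pz_2)(u)\,(Pz_3)(u).\]
We may assume $\eta>0$. Let $z=P\one_S/\|P\one_S\|$. By Cauchy-Schwarz,
\[\|M\|\ge M\Big(\frac{\one_S}{\sqrt{|S|}},z,z\Big)=\frac{\sum_{u\in S}z(u)^2}{\sqrt{|S|}}\ge\frac{\langle z,\one_S\rangle^2}{|S|^{3/2}}=\frac\eta{\sqrt{|S|}}.\]
Lemma~\ref{lem:tensor}, with parameter $\delta/6$, gives a restriction $M'$ to subspaces $Y_1,Y_2,Y_3$, of order $j=O(1)$ and score $\Omega(n^{-\delta/2})\,\eta/\sqrt{|S|}$. We extract sets from it using the classical tensorization argument for hypercontractive inequalities (see~\cite{Bec75,BBH12}).

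Let $\Psi$ be $\Pi_{Y_2}$ or $\Pi_{Y_3}$, viewed as an array indexed by $V^{2j}$. Let $\Psi_i$ be the result of applying $P$ to its first $i$ indices. A \emph{fiber} is a vector in $\R^V$ obtained from some $\Psi_{i-1}$ by fixing all indices except the $i$th. There are $n^{O(1)}$ fibers. We let $\cZ$ consist of the level sets of $Pf$ for all fibers $f$. Write $w=w(P,\cZ)$ and $W=(w^2(1+\ln n))^{1/4}$. By~\eqref{eq:decay}, every fiber satisfies $\|Pf\|_4\le W\|f\|$.

Define
\[E_i=\sum_{u_1,\dots,u_i}\Big(\sum_{u_{i+1},\dots,u_{2j}}\Psi_i(u_1,\dots,u_{2j})^2\Big)^2.\]
Fix $u_1,\dots,u_{i-1}$, and let $f$ range over the fibers of $\Psi_{i-1}$ with these initial indices. Their contribution to $E_i$ is
\[\Big\|\sum_f(Pf)^2\Big\|^2\le\Big(\sum_f\|Pf\|_4^2\Big)^2\le W^4\Big(\sum_f\|f\|^2\Big)^2,\]
where the square of a vector is taken entrywise. The right side is $W^4$ times their contribution to $E_{i-1}$. Hence $E_{2j}\le W^{8j}E_0$. In other words, for $i\in\{2,3\}$ the matrix $\Lambda_i=P^{\otimes j}\Pi_{Y_i}P^{\otimes j}$ has entrywise $4$-norm at most $W^{2j}\sqrt{\dim Y_i}$. By H\"older's inequality,
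\[\|M'\|_F^2=\sum_{I,I'\in V^j}\Pi_{Y_1}(I,I')\,\Lambda_2(I,I')\,\Lambda_3(I,I')\le W^{4j}\sqrt{\dim Y_1\cdot\dim Y_2\cdot\dim Y_3}.\]
So the score of $M'$ is at most $W^2=w\sqrt{1+\ln n}$, and (i) follows.\qed

\subsection{Proof of Proposition~\ref{prop:sets}(ii)}

Let $q\ge2/\delta$ be a constant integer. For $v\in V$ let $B_v=\diag(Pe_v)P$, and define an array indexed by $V^{2q}$ by
\[F(v_1,\dots,v_{2q})=\tr\big(B_{v_1}^\top B_{v_2}\cdots B_{v_{2q-1}}^\top B_{v_{2q}}\big).\]
For a sequence $\pi$ of fewer than $2q$ vertices, let $f_\pi\in\R^V$ be the vector whose $v$th entry is the Euclidean norm of the subarray $F(\pi,v,\cdot)$. Then $\|f_\pi\|$ is the norm of $F(\pi,\cdot)$. The family $\cZ$ consists of the level sets of all the vectors $f_\pi$ and $Pe_u$. Write $w=w(P,\cZ)$ and $w_\infty=w_\infty(P)$, and assume $\eta>0$.

\paragraph{The array is large on $S$.}
Let $z=P\one_S$ and $B=\sum_{v\in S}B_v=\diag(z)P$. Then $\|z\|^2=\langle z,\one_S\rangle=\eta|S|$, and $Bz$ is the entrywise square of $z$. By Cauchy-Schwarz, $\|Bz\|\ge\langle z,\one_S\rangle^2/|S|^{3/2}=\eta^2\sqrt{|S|}$. So $\|B\|\ge\eta^{3/2}$, and
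\begin{equation}\label{eq:Flarge}
\sum_{\pi\in S^{2q}}F(\pi)=\tr\big((B^\top B)^q\big)\ge\eta^{3q}.
\end{equation}

\paragraph{The array has small norm.}
Let $\mathcal B=\sum_vB_v\otimes B_v$. (Its norm is the square of Pisier's operator Hilbert norm~\cite{Pis96} of the family $(B_v)$.) Since $\tr(X)^2=\tr(X\otimes X)$,
\begin{equation}\label{eq:Fsmall}
\|F\|^2=\tr\big((\mathcal B^\top\mathcal B)^q\big)\le n^2\|\mathcal B\|^{2q}.
\end{equation}
Because $P^2=P$, we have $\mathcal B=\Lambda(P\otimes P)$, where $\Lambda$ is diagonal with entry $P_{uu'}$ in position $(u,u')$. Thus
\[\|\mathcal B\|\le\|\Lambda(I\otimes P)\|=\max_u\|\diag(Pe_u)P\|.\]
Fix $u$, and group the coordinates of $Pe_u$ by their rank in absolute value, into the ranges $[2^s,2^{s+1})$. By~\eqref{eq:decay}, the squared entries in group $s$ are at most $w\,w_\infty^2\,2^{-s/2}$. This group $Z$ lies in a level set of size at most $2^{s+1}$, so $\|\Pi_ZP\|^2\le w\,2^{(s+1)/2}$. Each group therefore contributes at most $2w\,w_\infty$ to the norm, and
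\begin{equation}\label{eq:calB}
\|\mathcal B\|\le2(1+\log n)\,w\,w_\infty.
\end{equation}

\paragraph{Extracting a set.}
Let $\Phi=\max_{U\in\cZ}|U\cap S|^2/|U|$. For $f=f_\pi$ with level sets $Z_i$, and with $f_{(n+1)}=0$, summation by parts and Cauchy-Schwarz give
\[\langle f,\one_S\rangle=\sum_i(f_{(i)}-f_{(i+1)})|Z_i\cap S|\le\sqrt\Phi\sum_if_{(i)}\big(\sqrt i-\sqrt{i-1}\big)\le\sqrt{\Phi(1+\ln n)}\,\|f\|.\]
Consequently, for each $0\le i<2q$,
\[\sum_{\pi\in S^{i+1}}\|F(\pi,\cdot)\|=\sum_{\pi\in S^i}\langle f_\pi,\one_S\rangle\le\sqrt{\Phi(1+\ln n)}\sum_{\pi\in S^i}\|F(\pi,\cdot)\|.\]
Chaining these inequalities and using~\eqref{eq:Flarge} and~\eqref{eq:Fsmall}, we get $\eta^{3q}\le(\Phi(1+\ln n))^q\,n\,\|\mathcal B\|^q$. With~\eqref{eq:calB}, this gives $\Phi\gtrsim n^{-1/q}\eta^3/(w\,w_\infty)$, and (ii) follows.\qed

\section{The Approximation Guarantees}\label{sec:approx}

It remains to choose parameters in Theorem~\ref{thm:main} and to combine the subgraphs it finds.

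\subsection{Densest $k$-Subgraph}

\begin{lemma}\label{lem:dks}
If Theorem~\ref{thm:main} applies with $K=k$, then D$k$S has a randomized polynomial time $O(d)$-approximation.
\end{lemma}

\begin{proof}
Guess the optimal number of edges $\OPT$, and let $\rho=\OPT/(kd)$. If $\rho<1$, it suffices to cover $\lfloor k/2\rfloor$ edges, or all edges if there are fewer.

Otherwise, start with $W=\emptyset$. While $|W|<k$ and $W$ induces fewer than $\OPT/2$ edges, apply Theorem~\ref{thm:main} to $G$ without the edges inside $W$, and add the output to $W$. The promise holds each time, since the optimal set still has average degree at least $\OPT/k=\rho d$. An output $X$ brings at least $\rho|X|/2$ new edges. At the end $|W|\le5k$, and $W$ induces at least $\min\{\OPT/2,\rho k/2\}=\OPT/(2d)$ edges. Deleting vertices of minimum degree until at most $k$ remain loses only a constant factor.
\end{proof}

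\begin{proof}[Proof of Theorem~\ref{thm:large}]
If $n/k<n^\eps$, use the greedy $O(n/k)$-approximation~\cite{AITT00}. Otherwise apply Lemma~\ref{lem:dks} in regime (A), where $d=(n/k)^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We apply Lemma~\ref{lem:dks} in regime (B), with $r=1/(1-\alpha)\in(2,4]$. Let
\[b=2\alpha-1=\frac{r-2}r,\qquad\sigma=\frac b{16r},\qquad\theta=\alpha-\sigma,\qquad a=b-2\sigma.\]
Then $\theta>1/2$, and $d=n^{\theta(1-\alpha)}$ is the claimed ratio. Since $\alpha=(r-1)/r$, condition~\eqref{eq:star} reads $\varphi_r(a)>rb+2\sigma/\alpha^2$.

Suppose that $r\le11/4$. Then $a\le r-2$ and $3a\le r-1$, so the second expression in~\eqref{eq:phi} equals $3a=3b-6\sigma$. It therefore suffices that
\[16r(3-r)>6+\frac{2r^2}{(r-1)^2}.\]
The left side is concave and the right side is convex, so we check the endpoints. At $r=2$ we have $32>14$, and at $r=11/4$ we have $11>536/49$.

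Suppose that $r\ge11/4$. Since $a<1/2$, the first expression in~\eqref{eq:phi} equals $\frac32a(r-1+a)$. By convexity, this is at least $\frac32b(r-1+b)-3\sigma(r-1+2b)$. Using $rb=r-2$, it suffices that
\[8(r^2-6)>3(r-1+2b)+2/\alpha^2.\]
At $r=11/4$ the left side is $12.5$ and the right side is less than $11.9$. For larger $r$, the left side has derivative at least $44$ and the right side has derivative less than $5$.
\end{proof}

\subsection{Smallest $p$-Edge Subgraph}

\begin{proof}[Proof of Corollary~\ref{cor:spes}]
Guess $k=\OPT$. For a given $\theta$, set $D=(n/k)^{1/(1+\theta)}$, so that $K=kd$. We show that whenever Theorem~\ref{thm:main} applies, we get ratio $O(d\log n)$.

Suppose that $p'$ more edges are needed, and let $\rho=p'/K$. If $\rho<1$, add the endpoints of $p'$ uncovered edges and stop. Otherwise, apply Theorem~\ref{thm:main} repeatedly to the uncovered edges, until at least $p'/2$ new edges are covered. Until then, the optimal set has average degree at least $p'/k=\rho d$ in the uncovered edges, so the promise holds. This phase adds at most $p'/\rho+4K=5K$ vertices, and there are $O(\log n)$ phases.

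Now take $\theta=3/4$, so that $d=(n/k)^{3/7}$. If $D\ge n^{\eps/2}$ we are in regime (A). If not, then $n/k\le n^\eps$ and we output all vertices. This proves the first statement. It also proves the second for $\alpha>3/4$, where $3/7<\alpha/(1+\alpha)$.

For $1/2<\alpha\le3/4$ we use regime (B), with $r=(1+\theta)/(1-\alpha)$. At $\theta=\alpha$ we have $r>3$ and $b=2\alpha-1\le1/2$. The right side of~\eqref{eq:star} is then $rb$, while the left side is at least $\frac32b(r-1+b)>rb$. By continuity, \eqref{eq:star} holds for some $\theta\in(1/2,\alpha)$. This gives $d=n^{\theta(1-\alpha)/(1+\theta)}$, whose exponent is less than $\alpha(1-\alpha)/(1+\alpha)$.
\end{proof}

\section{Discussions and Open Questions}\label{sec:open}

For $k>\sqrt n$, the optimal ratio for D$k$S is now known to be polynomially below the log-density threshold, but we have not determined it. Three questions seem most natural.

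\begin{enumerate}
\item Is there an $O(n^\eps\sqrt{n/k})$-approximation for all $k\ge\sqrt n$? By the blow-up argument in the introduction, this would be optimal under Conjecture~\ref{conj:pds}. In regime (A), the final contradiction needs only $d\gg\sqrt D$. The assumption $d\ge D^{3/4}$ is used to control very small sets in Lemma~\ref{lem:w}, so any improvement along these lines has to treat such sets differently.
\item The exponent of our running time grows very quickly as $\eps\to0$, because of the nested tensor powers in Claim~\ref{cl:leg}. Can Theorem~\ref{thm:large} be achieved in time $n^{\mathrm{poly}(1/\eps)}$?
\item The Sherali-Adams gaps of~\cite{CM18} also hold for hypergraph problems and for Small Set Bipartite Vertex Expansion~\cite{CDM17}. Can they too be beaten when the solution is large?
\end{enumerate}

\end{document}
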